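\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\F{{\mathbb F}}
\def\eps{{\varepsilon}}
\def\BB{{\mathcal B}}
\def\GG{{\mathcal G}}
\def\End{{\mathrm{End}}}
\def\Alt{{\mathrm{Alt}}}
\newcommand{\esp}[1]{\underset{#1}{\mathbb E}}
\newcommand{\qed}{\hfill $\Box$}

\begin{document}

\title{Alternating Groups and Finite Simple Groups of Higher Rank are Super-Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The non abelian finite simple groups are known to have generating sets of bounded size whose Cayley graphs are expanders. We prove that, outside Lie rank one, the generating sets can be chosen so that these graphs are super-expanders, that is, expanders with respect to every superreflexive Banach space. For the alternating and symmetric groups, and for groups of Lie type in bounded characteristic, we obtain expansion with respect to every Banach space of type $>1$. The proof adapts the local Fourier estimates and the zig-zag argument of Lafforgue and Liao to groups of unbounded rank.
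\end{abstract}

\tableofcontents

\section{Introduction}

Lafforgue \cite{laf-duke,laf-jta} obtained the first super-expanders from strong Banach property (T) for $SL_3$ over a non archimedean local field, and Liao \cite{liao} proved this property for $Sp_4$ and then for all simple groups of higher rank over such a field. Their proofs have two ingredients. The Fourier transform on a finite ring gives an exponentially small estimate for one local move, and a zig-zag made of such moves gives a Cauchy sequence of averaging operators. In this paper we use these ingredients to settle, outside Lie rank one, the super-expander version of the problem of making the finite simple groups into expanders.

We first fix the terminology.

\begin{defi}
A Banach space $X$ is of type $>1$ if there are $r>1$ and $T>0$ such that $\mathbb E\|\sum_i\pm x_i\|\leq T(\sum_i\|x_i\|^r)^{1/r}$ for every finite family $(x_i)$ in $X$, the signs being independent and uniform. It is superreflexive if it has an equivalent uniformly convex norm. Superreflexive spaces are of type $>1$.
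\end{defi}

\begin{defi}
Consider a family of finite groups $G$ with symmetric generating sets $S_G$ of bounded size. Its Cayley graphs are $X$-expanders if there is $C>0$ such that, for every $G$ in the family and every $f:G\to X$,
\begin{equation}\label{poincare}
\esp{g,g'\in G}\|f(g)-f(g')\|^2\leq C\esp{g\in G,\,s\in S_G}\|f(gs)-f(g)\|^2 .
\end{equation}
They are super-expanders if they are $X$-expanders for every superreflexive $X$.
\end{defi}

Let $\GG$ be the family consisting of the alternating groups $\Alt(n)$, $n\geq5$, the sporadic groups, and the finite simple groups of Lie type whose BN-pair has rank at least $2$. Thus $\GG$ contains all non abelian finite simple groups other than $PSL_2(q)$, $PSU_3(q)$, ${}^2B_2(q)$ and ${}^2G_2(q)$. Our main result is the following.

\begin{thm}\label{main}
There are an integer $\kappa$ and, for each $G\in\GG$, a symmetric generating set $S_G$ with at most $\kappa$ elements, such that
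\begin{itemize}
\item (i) the Cayley graphs of all the groups in $\GG$ form a family of super-expanders;
\item (ii) for every $p_0$, the Cayley graphs of the alternating groups and of the groups of Lie type in $\GG$ of characteristic at most $p_0$ are $X$-expanders for every Banach space $X$ of type $>1$.
\end{itemize}
\end{thm}

{\bf Remark 1.} The sets $S_G$ do not depend on $X$. Inequality \eqref{poincare} passes to all Schreier graphs, and by the usual argument it prevents a uniform (coarse) embedding of the graphs in $X$.

{\bf Remark 2.} Superreflexivity enters only through known results on $SL_3(\Z)$ and $Sp_4(\Z)$, namely theorem \ref{known} (a). Yao \cite{yao} has recently proved strong Banach property (T) for $SL_3(\mathbb R)$ with respect to spaces of type $>1$. Since Banach property (T) passes to lattices \cite[proposition 5.3]{laf-jta}, his theorem removes the bound on the characteristic in (ii), except for $PSp_4(q)$, $PSU_4(q)$ and $PSU_5(q)$.

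{\bf Remark 3.} We prove nothing about the groups of Lie rank one.

\begin{cor}\label{sym}
The symmetric groups have generating sets of bounded size whose Cayley graphs are $X$-expanders for every Banach space $X$ of type $>1$.
\end{cor}

For Hilbert spaces, corollary \ref{sym} is due to Kassabov \cite{kas-sym}, and theorem \ref{main} to Kassabov, Lubotzky and Nikolov \cite{kln}, building on \cite{kas-sym,kas-univ}. Their theorem also covers rank one except for the Suzuki groups, which were added in \cite{bgt}. Ordinary expanders are $X$-expanders for the uniformly curved spaces of Pisier \cite{pis}, such as $L^r$ with $1<r<\infty$, but this does not give the result for a general superreflexive space. Kassabov's proof for $\Alt(n)$ relies on character estimates, which are specific to Hilbert spaces.

The super-expanders of Mendel and Naor \cite{mn} are built by graph products. Those of \cite{laf-jta,liao} are quotients of a fixed lattice in a non archimedean group. Oppenheim \cite{opp-sl} treated $SL_n(\Z)$, de Laat and de la Salle \cite{dlds} treated the real lattices of higher rank, and Oppenheim \cite{opp-st} treated Steinberg groups over commutative rings, with $C_2$ excluded. In each of these families of Cayley graphs the rank is fixed. To our knowledge, no infinite family of alternating groups, and no family of simple groups of unbounded rank, was known to give super-expanders.

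Several other ideas are borrowed. Running the zig-zag on products of averages over root subgroups is due to Oppenheim \cite{opp-sl}; see also \cite{dlds,opp-st}. Proposition \ref{module} is a Banach counterpart of the relative property (T) used in \cite{kas-univ}. Lemma \ref{angle} is a form of Oppenheim's Banach version \cite{opp-ang} of the angle criterion of Dymara--Januszkiewicz and Ershov--Jaikin-Zapirain \cite{ej}. Generating alternating groups by polynomial transvections with small angles is the approach of Caprace--Kassabov \cite{ck} and Bartholdi--Kassabov \cite{bk}. The final reduction to bounded products follows \cite{kln}. What makes these tools fit together is that our local estimates depend neither on the characteristic nor on the size of the module involved, and that they apply to a group generated by linear and bilinear transvections.

The plan is as follows. Section 2 sets up the language and states theorem \ref{rank2} on the root subgroups of $SL_3$ and $Sp_4$ over $\F_p[t]$, uniformly in $p$. Section 3 proves it by a zig-zag. Section 4 treats the linear groups of unbounded rank, and section 5 the alternating groups. Section 6 deduces theorem \ref{main}.

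\section{Root subgroups of $SL_3(\F_p[t])$ and $Sp_4(\F_p[t])$}

From now on $X$ is a fixed Banach space of type $>1$. After complexification we may assume that it is complex. The space $E=\ell^2(\N;X)$ is of type $>1$, and it is superreflexive if $X$ is. All representations are linear isometric representations on closed subspaces of $E$, and we write $gv$ for $\pi(g)v$. For a finite subgroup $H$, we denote by $P_H=\mathbb E_{g\in H}\,\pi(g)$ the projection onto the $H$-invariant vectors. Its norm is at most $1$.

The type of $E$ is used through the following consequence of Bourgain's Hausdorff--Young inequality \cite{bou}; see \cite[section 2]{laf-jta}.

\begin{prop}\label{bourgain}
There are $c_0\geq1$ and $\eps>0$ such that, for every finite abelian group $A$ and every $f:A\to E$,
$$\esp{\chi\in\widehat A}\Big\|\esp{a\in A}\chi(a)f(a)\Big\|\leq c_0|A|^{-\eps}\max_{a\in A}\|f(a)\|.$$
\end{prop}

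We fix an integer $h\geq1$ with $c_0\leq2^{\eps h/2}$, and we put
$$\theta=2^{-\eps/2}<1,\qquad C_0=2^{h+1}\theta^{-h}.$$

\begin{defi}
A test sequence is a sequence $(G_j,\pi_j,v_j)_{j\geq1}$, where $\pi_j$ is a representation of a group $G_j$ and $v_j$ is a vector of norm at most $1$. A sequence of subsets $A_j\subset G_j$ is controlled if
$$\lim_{j\to\infty}\ \sup_{g\in A_j}\|\pi_j(g)v_j-v_j\|=0.$$
\end{defi}

We drop the index $j$. Primes, fields, dimensions and modules may all depend on it, and ``bounded'' means bounded independently of $j$. Test sequences pull back along homomorphisms. Inverses, bounded unions and bounded products of controlled sets are controlled, hence so are conjugates and commutators formed from controlled sets. A finite subgroup $H$ is controlled if and only if $\|P_Hv-v\|\to0$. We also have
\begin{equation}\label{telescope}
\|P_{H_1}\cdots P_{H_m}v-v\|\leq\sum_{i=1}^m\|P_{H_i}v-v\|.
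\end{equation}
Whenever primes $p=p_j$ occur in a test sequence, we assume that
\begin{equation}\label{star}
\text{the primes $p_j$ are bounded, or $X$ is superreflexive.}\tag{$*$}
\end{equation}

We use the following known results.

\begin{thm}\label{known}
Suppose that
\begin{itemize}
\item (a) $\Gamma=SL_3(\Z)$ or $Sp_4(\Z)$ and $B$ is superreflexive, or
\item (b) $\Gamma=Sp_4(\F_2[t])$ and $B$ is of type $>1$.
\end{itemize}
Then $\Gamma$ has a finite generating set. For every such set $S$ and every isometric representation of $\Gamma$ on $B$, there is $C>0$ such that $\mathrm{dist}(v,B^\Gamma)\leq C\max_{s\in S}\|sv-v\|$ for all $v\in B$.
\end{thm}

Part (a) is due to Oppenheim \cite{opp-sl} for $SL_3(\Z)$ and to de Laat and de la Salle \cite{dlds} for $Sp_4(\Z)$. Part (b) follows from Liao's theorem \cite{liao} in characteristic $2$ and from \cite[proposition 5.3]{laf-jta}, because $\Gamma$ is a lattice in $Sp_4(\F_2((t^{-1})))$. We apply the theorem to the $\ell^2$-sum of the representations in a test sequence. It then says that $\Gamma$ is controlled as soon as $S$ is.

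Let $R=\F_p[t]$, and let $R_n$ be the additive group of polynomials of degree $<n$. Let $\Lambda$ be $SL_3(R)$ or $Sp_4(R)$. We number its $6$ or $8$ roots in cyclic order, starting from a long root; in $SL_3$ all roots count as long. We denote by $u_i:R\to\Lambda$ the corresponding root homomorphisms. In $SL_3$ we may take for $u_1,\dots,u_6$ the elementary matrices $u_{12},u_{13},u_{23},u_{21},u_{31},u_{32}$. There $u_i(R)$ commutes with $u_{i\pm1}(R)$, and
\begin{equation}\label{A2}
[u_{i-1}(f),u_{i+1}(g)]=u_i(\pm fg).
\end{equation}
In $Sp_4$, let $\lambda,\sigma,\omega,\mu$ be four consecutive roots, in either direction, with $\lambda$ long. Then
\begin{equation}\label{C2}
[u_\lambda(g),u_\mu(f)]=u_\sigma(\pm fg)\,u_\omega(\pm f^2g),\qquad
[u_\sigma(g),u_\mu(f)]=u_\omega(\pm2fg),
\end{equation}
and the other pairs among these four root subgroups commute. The signs depend only on the roots.

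Let $\Sigma$ be the set of all $u_i(1)$ and $u_i(t)$. For $\Lambda=Sp_4(\F_2[t])$ we let $\Sigma$ be a fixed finite generating set instead.

\begin{thm}\label{rank2}
In a test sequence for the groups $\Lambda$, if $\Sigma$ is controlled, then $u_i(R)$ is controlled for every long root $i$.
\end{thm}

\section{Proof of theorem \ref{rank2}}

The case of $Sp_4(\F_2[t])$ is theorem \ref{known} (b), so in this section $p$ is odd whenever $\Lambda=Sp_4(R)$. We reduce the theorem to the convergence of a sequence of averaging operators. We then prove the convergence by a zig-zag made of two kinds of moves, and finally we estimate the moves.

Write $P_i(\ell)=P_{u_i(R_\ell)}$, and put
\begin{align*}
W_n&=P_1(n)P_2(3n)P_3(n)P_4(n)P_5(3n)P_6(n)&&\text{for }SL_3,\\
W_n&=P_1(n)P_2(3n)P_3(7n)P_4(n)P_5(n)P_6(3n)P_7(7n)P_8(n)&&\text{for }Sp_4.
\end{align*}

\begin{prop}\label{cauchy}
For every representation of $\Lambda$ and every $n\geq100$,
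$$\|W_n-W_{n+1}\|\leq30\,C_0\,n\,\theta^{\lfloor n/10\rfloor}.$$
\end{prop}

{\bf Proof of theorem \ref{rank2} assuming proposition \ref{cauchy}:}
The groups $u_i(\F_p)$ are controlled. This is clear if $p$ is bounded. Otherwise it follows from \eqref{star} and theorem \ref{known} (a), since the $u_i(1)$ generate $SL_3(\Z)$, respectively $Sp_4(\Z)$.

By induction on $m$, the groups $u_i(\F_pt^m)$ are controlled for each fixed $m$. For $SL_3$ this follows from \eqref{A2} with $g=t$. For $Sp_4$, the second relation in \eqref{C2} with $f=t$ gives the long roots in degree $m+1$ from the short roots in degree $m$. The first relation with $f=1$ then gives the short roots in degree $m+1$.

By \eqref{telescope}, we get $\|W_nv-v\|\to0$ as $j\to\infty$, for each fixed $n$. Let $r_n$ be the sum of the bounds in proposition \ref{cauchy} over the indices $\geq n$, so that $r_n\to0$. For $m\geq n\geq100$ the vector $W_mv$ is fixed by $u_1(R_m)$. Hence
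$$\sup_{f\in R}\|u_1(f)v-v\|\leq2\sup_{m\geq n}\|W_mv-v\|\leq2\|W_nv-v\|+2r_n.$$
Letting $j\to\infty$ and then $n\to\infty$ shows that $u_1(R)$ is controlled. Any long root can be numbered first. \qed

\medskip
The two moves are the subject of the next two lemmas. We state the first for an arbitrary module, as this is needed in section 4.

\begin{lem}\label{move}
Let $M$ be an $R$-module and $N\subset M$ a finite additive subgroup, and put $N_c=N+tN+\dots+t^{c-1}N$. Let $x:R\to G$ and $y,z:M\to G$ be homomorphisms to a group $G$. Suppose that $z(M)$ commutes with $x(R)$ and $y(M)$, and that $[x(f),y(w)]=z(\gamma fw)$ for some $\gamma\in\F_p^*$. Let $a,b,c,k\geq1$ satisfy
$$k\leq\min(a,\,b,\,c+1,\,a+b-1-c),$$
and put $D=P_{z(N_c)}-P_{z(N_{c+1})}$. Then in every representation of $G$, both $P_{x(R_a)}DP_{y(N_b)}$ and $P_{y(N_b)}DP_{x(R_a)}$ have norm at most $C_0\theta^k$.
\end{lem}

\begin{lem}\label{short}
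Let $\lambda,\sigma,\omega,\mu$ be as in \eqref{C2}, and let $\ell_\lambda,c,\ell_\omega,\ell_\mu>k\geq1$. Suppose that one of the following holds:
$$\mathrm{(S1)}\ \ \ell_\lambda\geq c,\ \ \ell_\omega\geq c+2k;\qquad\qquad
\mathrm{(S2)}\ \ \ell_\mu>c,\ \ \ell_\omega\geq2c+k.$$
Then $P_\lambda(\ell_\lambda)\big(P_\sigma(c)-P_\sigma(c+1)\big)P_\omega(\ell_\omega)P_\mu(\ell_\mu)$ has norm at most $C_0\theta^k$, and so does the product of the same four factors in reverse order.
\end{lem}

{\bf Proof of proposition \ref{cauchy} assuming lemmas \ref{move} and \ref{short}:}
Put $k=\lfloor n/10\rfloor$. We consider words in the letters $P_i(\ell_i)$, and call $\ell_i$ the level of the letter. All levels will be at least $n$. A move changes the level of one letter from $c$ to $c+1$, or back. It changes the operator by at most $C_0\theta^k$ in each of the following situations.
\begin{itemize}
\item (L) The letter is long, it stands between the two adjacent roots, and their levels satisfy $a+b\geq c+1+k$. This is lemma \ref{move} with $M=R$ and $N=\F_p$.
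\item (S1), (S2) The letter is the $\sigma$ of four consecutive letters $\lambda,\sigma,\omega,\mu$, read in either direction, as in lemma \ref{short}.
\end{itemize}
We go from $W_n$ to $W_{n+1}$ in at most $30n$ moves. The two end letters cannot be moved, so we also use an exact rewriting which brings them inside.

{\it The group $SL_3$.} If $\ell_2\geq\ell_1+\ell_3$, then $u_1(R_{\ell_1})u_2(R_{\ell_2})u_3(R_{\ell_3})$ is a subgroup by \eqref{A2}. Both $P_1P_2P_3$ and $P_3P_2P_1$ equal the average over it. The same holds for the letters $4,5,6$. So, with the levels of $W_n$,
$$P_1P_2P_3\,P_4P_5P_6=P_3P_2P_1\,P_6P_5P_4 .$$
On the right, the roots again follow each other around the hexagon. There we raise $\ell_1$ and $\ell_6$ to $n+1$ by (L). The halves are still subgroups, so we return to the original order.

Next we raise the four inner levels to $4n$, always raising a smallest one, say $c$. Such a letter has an inner neighbour of level $\geq c$ and another neighbour of level $\geq n$, so (L) applies. The same procedure leads from $W_{n+1}$ to the same word. We have used at most $16n+2$ moves.

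{\it The group $Sp_4$.} If $\ell_2\geq\ell_1+\ell_4$ and $\ell_3\geq\ell_2+\ell_4$, then the first four letters form a subgroup by \eqref{C2}, and their order can be reversed. The same holds for the last four. So, with the levels of $W_n$,
$$P_1P_2P_3P_4\,P_5P_6P_7P_8=P_4P_3P_2P_1\,P_8P_7P_6P_5 .$$
On the right we raise $\ell_1$ to $n+1$ by (L), and then $\ell_8$ to $n+1$ by (S1) for $(\lambda,\sigma,\omega,\mu)=(1,8,7,6)$. The halves are still subgroups, so we return to the original order. The inner levels are
$$(\ell_2,\dots,\ell_7)=(3n,7n,n,n,3n,7n).$$
Put $m=\lceil13n/2\rceil$, and note that $m+2k\leq7n$. We proceed as follows.
\begin{enumerate}
\item Raise $\ell_5$ and $\ell_4$ alternately, by one unit at a time, from $n$ to $m$. For $\ell_5$ use (L), which applies because $\ell_4=c$ and $\ell_6\geq3n$. For $\ell_4$ use (S1) for $(5,4,3,2)$.
\item Raise $\ell_3$ to $7n+7$ by (L). Here $\ell_2+\ell_4\geq9n$.
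\item Raise $\ell_2$ to $3n+3$ by (S2) for $(1,2,3,4)$. Here $\ell_4=m>c$ and $2c+k\leq7n$.
\item Raise $\ell_6$ to $m$ by (S1) for $(5,6,7,8)$.
\item Raise $\ell_7$ to $7n+7$ by (L). Here $\ell_6+\ell_8\geq15n/2\geq7n+7+k$.
\item Lower $\ell_6$ to $3n+3$, and then $\ell_4$ and $\ell_5$ alternately to $n+1$, by the moves of steps 4 and 1 taken backwards.
\end{enumerate}
We arrive at $W_{n+1}$ after at most $29n+25\leq30n$ moves. \qed

\medskip
Both moves come from the following estimate. It is a group-theoretic form of Lafforgue's variant of the fast Fourier transform \cite[lemma 4.4]{laf-jta}, with a bound that does not depend on $p$.

\begin{lem}\label{fft}
Let $A=\langle x_1,\dots,x_k\rangle$, $B=\langle y_1,\dots,y_k\rangle$ and $Z$ be finite abelian groups of exponent dividing $p$, consisting of linear isometries of a closed subspace of $E$. Suppose that $Z$ commutes with $A$ and $B$, and that $[x_r,y_s]=z_{s-r}$ for some family $(z_d)_{|d|<k}$ in $Z$. Let $Z'\subset Z$ be a subgroup containing $z_d$ for all $d<0$. Then
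$$\|P_AP_BP_{Z'}(1-z_0)\|\leq C_0\theta^k\quad\text{and}\quad\|P_BP_AP_{Z'}(1-z_0)\|\leq C_0\theta^k.$$
\end{lem}

{\bf Proof of lemma \ref{move} assuming lemma \ref{fft}:}
We have $D=\mathbb E_{w\in N}\,P_{z(N_c)}\big(1-z(\gamma t^cw)\big)$, so it suffices to treat a fixed $w\in N$. The integers $m$ with $0\leq m<a$ and $0\leq c-m<b$ form an interval of cardinality $\min(a,b,c+1,a+b-1-c)$. Choose consecutive integers $m_1>\dots>m_k$ in it, and put
$$x_r=x(t^{m_r}),\qquad y_s=y(t^{c-m_s}w).$$
Then $[x_r,y_s]=z(\gamma t^{c+s-r}w)$, which lies in $z(N_c)$ when $s<r$. We apply lemma \ref{fft} with $Z=z(N_{c+k})$ and $Z'=z(N_c)$. This concludes the proof, because $P_{x(R_a)}$ absorbs $P_A$ and $P_{y(N_b)}$ absorbs $P_B$, on either side. \qed

\medskip
{\bf Proof of lemma \ref{short} assuming lemma \ref{fft}:}
The projection $P_\omega(\ell_\omega)$ commutes with the four root subgroups, so we may work on its range $F$. Let $m_1>\dots>m_k$ be the integers $k,\dots,1$ in case (S1), and $c,\dots,c-k+1$ in case (S2). In both cases
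$$0\leq m_r<\ell_\mu,\qquad0\leq c-m_s<\ell_\lambda,\qquad\ell_\omega\geq c+k+m_1.$$
For $a\in\F_p$ put $x_r=u_\mu(t^{m_r})$ and $y_s=u_\lambda(at^{c-m_s})$. Let $Z=u_\sigma(R_{c+k})$ and $Z'=u_\sigma(R_c)$.

By \eqref{C2}, the $\omega$-components of the commutators of $x_r$ with $y_s$ and with the elements of $Z$ have degree at most $c+k-1+m_1$. They therefore act trivially on $F$. So on $F$ the group $Z$ commutes with all $x_r$ and $y_s$, and $[x_r,y_s]=u_\sigma(\pm at^{c+s-r})$. We apply lemma \ref{fft} and average over $a$, as in the previous proof. \qed

\medskip
{\bf Proof of lemma \ref{fft}:}
The second inequality follows from the first, applied to the sequences $(y_k,\dots,y_1)$ and $(x_k,\dots,x_1)$. Indeed this replaces each $z_d$ by $z_d^{-1}$, and $1-z_0=-z_0(1-z_0^{-1})$.

Put $l=\lfloor k/h\rfloor$. It suffices to prove the bound $2\cdot2^{h-\eps hl/2}$, which is at most $C_0\theta^k$. This bound is trivial when $h-\eps hl/2\geq0$. So we assume that $h-\eps hl/2<0$, and in particular $l\geq1$.

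The group $Z_0=\langle z_0,\dots,z_{h-1}\rangle$ has at most $p^h$ characters $\chi$. The operators $Q_\chi=\mathbb E_{z\in Z_0}\overline{\chi(z)}z$ are projections of norm at most $1$ with sum $1$, and $Q_\chi(1-z_0)=(1-\chi(z_0))Q_\chi$. Fix $\chi$ with $\chi(z_0)\neq1$, and let $F$ be the range of $Q_\chi P_{Z'}$. It is invariant under $A$ and $B$. On $F$, the element $z_d$ acts trivially for $d<0$, and by the scalar $\chi(z_d)$ for $0\leq d<h$.

For $1\leq i\leq l$, let $A_i$ and $B_i$ be generated by the $x_r$, respectively the $y_r$, with $(i-1)h<r\leq ih$. On $F$, the group $A_i$ commutes with $B_{i'}$ when $i>i'$. Hence, on $F$,
\begin{equation}\label{interleave}
P_AP_B=P_A\,(P_{A_1}P_{B_1})\cdots(P_{A_l}P_{B_l})\,P_B .
\end{equation}

Fix $i$. Let $a\mapsto x(a)$ and $b\mapsto y(b)$ be the surjections of $\F_p^h$ onto $A_i$ and $B_i$ given by the generators. On $F$ we have $y(b)x(a)=\beta(a,b)\,x(a)y(b)$ for a scalar bicharacter $\beta$. The matrix of $\beta$ is triangular, and its diagonal entries are non trivial $p$-th roots of unity. So $b\mapsto\beta(\cdot,b)$ is a bijection onto the dual of $\F_p^h$.

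Let $w\in F$ be fixed by $B_i$. Then $y(b)P_{A_i}w=\mathbb E_a\,\beta(a,b)\,x(a)w$ for every $b$. Since $y(b)$ is an isometry, proposition \ref{bourgain} gives
$$\|P_{A_i}w\|=\esp{b}\Big\|\esp{a}\beta(a,b)\,x(a)w\Big\|\leq c_0p^{-\eps h}\|w\|\leq p^{-\eps h/2}\|w\|.$$
By \eqref{interleave}, $P_AP_B$ has norm at most $p^{-\eps hl/2}$ on $F$. Summing over $\chi$, we obtain the bound $2p^{h-\eps hl/2}\leq2\cdot2^{h-\eps hl/2}$. \qed

\section{Linear groups of unbounded rank}

Let $q$ be a power of $p$, and let $V=\F_q^\nu$ with $\nu\geq1$. We identify $V$ with the field $\F_{q^\nu}$, and let $\tau\in\End(V)$ be multiplication by a generator of $\F_{q^\nu}^*$. Then $\F_p[\tau]$ is a field of order $q^\nu$. With $t$ acting through $\tau$, both $V$ and its dual $V^*$ are simple $R$-modules. Fix non zero elements $e\in V$ and $\varphi\in V^*$.

Let $d\in\{4,5\}$. For $i\neq l$ and $a\in\End(V)$, let $u_{il}(a)\in SL(V^d)$ be the map which adds $a(\xi_l)$ to the $i$-th component of $(\xi_1,\dots,\xi_d)$. Put
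$$\Sigma_d=\{u_{il}(1),\ u_{il}(\tau),\ u_{il}(e\otimes\varphi)\ :\ i\neq l\}.$$

\begin{thm}\label{linear}
In a test sequence for the groups $SL(V^d)$, if $\Sigma_d$ is controlled, then all the subgroups $u_{il}(\End(V))$ are controlled.
\end{thm}

These subgroups have order $q^{\nu^2}$, while theorem \ref{rank2} only reaches subgroups of order $q^{\nu}$. The gap is filled by the following proposition, in which the size of $N$ is arbitrary.

\begin{prop}\label{module}
Let $M$ be an $R$-module and $N\subset M$ a finite additive subgroup. Let $y_1,y_2,y_3$ be the inclusions of the three copies of $M$ in $SL_3(R)\ltimes M^3$. In a test sequence for these groups, if $\Sigma$ and $y_1(N)$ are controlled, then $y_1(RN)$ is controlled, where $RN$ is the submodule generated by $N$.
\end{prop}

{\bf Proof of theorem \ref{linear} assuming proposition \ref{module}:}
Evaluation at $\tau$ makes $SL_3(R)$ act on any three of the $d$ components. By theorem \ref{rank2}, all the groups $u_{il}(\F_p[\tau])$ are controlled. Taking commutators with the elements $u_{lm}(e\otimes\varphi)$, we see that all the groups $u_{im}(N)$ are controlled, where $N=V\otimes\varphi$.

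Let $M=\End(V)$, with $t$ acting by right multiplication by $\tau$. Then $RN=V\otimes V^*=M$. Send $y_i(a)$ to $u_{4i}(a)$ for $i=1,2,3$, and send $g\in SL_3(R)$ to ${}^tg^{-1}(\tau)$, acting on the first three components. This defines a homomorphism $SL_3(R)\ltimes M^3\to SL(V^d)$, which maps $\Sigma$ into $\Sigma_d^{-1}$. By proposition \ref{module}, $u_{41}(M)$ is controlled. The other pairs of indices are treated in the same way. \qed

\medskip
{\bf Proof of proposition \ref{module}:}
By theorem \ref{rank2}, $u_{12}(R)$ and $u_{21}(R)$ are controlled. We have
$$[u_{12}(f),y_2(w)]=y_1(fw),\qquad[u_{21}(f),y_1(w)]=y_2(fw).$$
So $y_1(N_n)$ and $y_2(N_n)$ are controlled for each fixed $n$.

For $m>n\geq1$, consider the words
$$T_m(c_1,c_2)=P_{u_{12}(R_m)}\,P_{y_1(N_{c_1})}\,P_{y_2(N_{c_2})}\,P_{u_{21}(R_m)} .$$
For $n\leq c<m$ we make the moves $(c,c)\mapsto(c+1,c)\mapsto(c+1,c+1)$. Lemma \ref{move} applies with $k=c$ to the first three letters for the first move, and to the last three letters for the second. Therefore
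$$\|T_m(n,n)-T_m(m,m)\|\leq\frac{2C_0\theta^n}{1-\theta}.$$
Since $y_1(M)$ commutes with $u_{12}(R)$, the vector $T_m(m,m)v$ is fixed by $y_1(N_m)$. Hence
$$\sup_{w\in RN}\|y_1(w)v-v\|\leq2\sup_{m>n}\|T_m(n,n)v-v\|+\frac{4C_0\theta^n}{1-\theta}.$$
By \eqref{telescope}, the first term on the right tends to $0$ as $j\to\infty$. We then let $n\to\infty$. \qed

\section{Alternating groups}

We keep the notation of section 4, with $q=2$ and $d=5$. Let $\BB=V\otimes V^*\otimes V^*$ be the space of bilinear maps $V\times V\to V$. For distinct indices $i,l,m$ and $\beta\in\BB$, let $w_{ilm}(\beta)$ be the permutation of $V^5$ which adds $\beta(\xi_l,\xi_m)$ to the component $\xi_i$. The map $w_{ilm}$ is a homomorphism.

All the permutations $u_{il}(a)$ and $w_{ilm}(\beta)$ fix $0$. They are even, since each of them ignores one of the five components. So they lie in $G=\Alt(V^5\setminus\{0\})\simeq\Alt(32^\nu-1)$.

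\begin{thm}\label{alt}
In a test sequence for the groups $G$, if $\Sigma_5$ and the element $w_{124}(e\otimes\varphi\otimes\varphi)$ are controlled, then $G$ is controlled.
\end{thm}

The group $G$ is too large to be a bounded product of abelian subgroups, so we use angles instead. Put
$$H_i=u_{i,i+1}(\End(V))\quad(1\leq i\leq5,\text{ indices modulo }5),\qquad H_6=w_{124}(\BB).$$

\begin{prop}\label{orth}
The subgroups $H_1,\dots,H_6$ generate $G$. In every representation of $G$, and for all $i\neq l$,
$$\|P_{H_i}P_{H_l}-P_{\langle H_i,H_l\rangle}\|\leq C_0\nu^3\theta^\nu.$$
\end{prop}

\begin{lem}\label{angle}
For every $m$ there is $\eta>0$ with the following property. Let $G$ be a finite group generated by subgroups $H_1,\dots,H_m$. Suppose that, in some representation, $\|P_{H_i}P_{H_l}-P_{\langle H_i,H_l\rangle}\|\leq\eta$ for all $i\neq l$. Then every vector $v$ satisfies
$$\|v-P_Gv\|\leq2m\max_i\|v-P_{H_i}v\|.$$
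\end{lem}

{\bf Proof of theorem \ref{alt} assuming proposition \ref{orth} and lemma \ref{angle}:}
The groups $H_1,\dots,H_5$ are controlled by theorem \ref{linear}. The permutations of the five components are bounded products of the $u_{il}(1)$. So, for a subgroup $N\subset\BB$, whether $w_{ilm}(N)$ is controlled does not depend on $(i,l,m)$.

We apply proposition \ref{module} three times with $M=\BB$, letting $t$ act on each tensor factor in turn. In each case $SL_3(R)$ acts on the first three components of $V^5$.
\begin{itemize}
\item For the first factor, $g$ acts by $g(\tau)$, and $y_i=w_{i45}$.
\item For the second factor, $g$ acts by ${}^tg^{-1}(\tau)$, and $y_i=w_{4i5}$.
\item For the third factor, $g$ acts by ${}^tg^{-1}(\tau)$, and $y_i=w_{45i}$.
\end{itemize}
Each choice defines a homomorphism $SL_3(R)\ltimes M^3\to G$. Starting from $N=\F_2\,e\otimes\varphi\otimes\varphi$, we control successively $V\otimes\varphi\otimes\varphi$, then $V\otimes V^*\otimes\varphi$, then $\BB$. Thus $H_6$ is controlled.

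By passing to subsequences, we may assume that $\nu$ is bounded or tends to infinity. In the first case $G$ is a bounded product of the $H_i$. In the second case $C_0\nu^3\theta^\nu\to0$, and lemma \ref{angle} gives $\|v-P_Gv\|\to0$. \qed

\medskip
{\bf Proof of proposition \ref{orth}:}
Iterated commutators of $H_1,\dots,H_5$ give all the $u_{il}(a)$, so these subgroups generate $SL_{5\nu}(\F_2)$. By a theorem of Kantor and McDonough \cite{km}, for $n\geq3$ a group of permutations of $\F_2^n\setminus\{0\}$ which properly contains $SL_n(\F_2)$ contains the alternating group. Since $H_6$ contains non linear maps, the six subgroups generate $G$.

Two of the subgroups commute unless one of them reads a component that the other modifies. For commuting subgroups the operator to be estimated is $0$. The remaining pairs $(H,H')$ are listed below. In each of them, $H$ reads the indicated component and $H'$ modifies it.
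$$\begin{array}{c|c|c}
(H,H')&\text{component}&Z\\\hline
(H_i,H_{i+1}),\ i\text{ modulo }5&\xi_{i+1}&u_{i,i+2}(\End(V))\\
(H_5,H_6)&\xi_1&w_{524}(\BB)\\
(H_6,H_2)&\xi_2&w_{134}(\BB)\\
(H_6,H_4)&\xi_4&w_{125}(\BB)
\end{array}$$
In each case the commutators of $H$ and $H'$ lie in $Z$, and $Z$ commutes with $H$ and $H'$.

Choose coordinates on $V^5$ from a basis of $V$. For a coordinate $\zeta$ and a monomial $f$ not involving it, let $g(\zeta,f)$ be the permutation which adds $f$ to $\zeta$. Let $\zeta_1,\dots,\zeta_\nu$ be the coordinates of the indicated component. The elementary abelian group $Z$ has a basis of at most $\nu^3$ elements of the form $z=g(\zeta,ff')$, where
$$x_r=g(\zeta,\zeta_rf)\in H,\qquad y_r=g(\zeta_r,f')\in H'\qquad(1\leq r\leq\nu).$$
Here $f=1$ in the first two rows of the table, and $f$ is a coordinate of the other argument of $w_{124}$ in the last two. We have $[x_r,y_r]=z$, and $[x_r,y_s]=1$ for $r\neq s$. In particular $Z=[H,H']$, so
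$$P_HP_{H'}P_Z=P_{H'}P_HP_Z=P_{\langle H,H'\rangle}.$$

Lemma \ref{fft} with $Z'=\{1\}$ gives $\|P_HP_{H'}(1-z)\|\leq C_0\theta^\nu$ for each basis element $z$. Every element of $Z$ is a product of at most $\nu^3$ basis elements, and $1-zz'=(1-z)+(1-z')z$. Averaging over $Z$, we get $\|P_HP_{H'}(1-P_Z)\|\leq C_0\nu^3\theta^\nu$. The same argument applies to $P_{H'}P_H$. \qed

\medskip
{\bf Proof of lemma \ref{angle}:}
Write $P_i=P_{H_i}$, $P_{il}=P_{\langle H_i,H_l\rangle}$ and $\delta(u)=\max_i\|u-P_iu\|$. Assume $\eta\leq1/2$. The identity
$$u-P_{il}u=(u-P_iP_lu)+(P_iP_l-P_{il})(u-P_{il}u)$$
and \eqref{telescope} give $\|u-P_{il}u\|\leq4\delta(u)$. The operator $P_iP_l-P_lP_i$ has norm at most $2\eta$ and vanishes on $P_{il}u$. Therefore
$$\|(1-P_i)P_lu\|\leq\|(1-P_i)u\|+8\eta\,\delta(u)\qquad(i\neq l).$$
In particular $\delta(P_lu)\leq(1+8\eta)\delta(u)$.

Let $T=P_1\cdots P_m$, and apply its factors to $u$ one at a time. The $i$-th defect vanishes just after $P_i$ is applied, and each later factor increases it by at most $8\eta(1+8\eta)^m\delta(u)$. So
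$$\delta(Tu)\leq8m\eta(1+8\eta)^m\delta(u)\leq\delta(u)/2$$
if $\eta$ is small enough. Since $\|Tu-u\|\leq m\delta(u)$, the sequence $T^nv$ converges to a $G$-invariant vector at distance at most $2m\delta(v)$ from $v$. As $P_GT=P_G$, this vector is $P_Gv$. \qed

\section{Extension to the finite simple groups of higher rank}

We use the solution of the Liebeck--Nikolov--Shalev conjecture, due to Gill, Lifshitz, Pyber and Szab\'o \cite{glps} and Lifshitz \cite{lif}.

\begin{thm}\label{lns}
There is an absolute constant $C$ such that, for every non abelian finite simple group $G$ and every subset $A\subset G$ with $|A|\geq2$, the group $G$ is a product of at most $C\log|G|/\log|A|$ conjugates of $A$.
\end{thm}

It remains to find a large subgroup which the previous sections control.

\begin{lem}\label{large}
There is an absolute constant $K$ such that all but finitely many $G\in\GG$ contain a subgroup $A_G$ and a subset $\Sigma_G$ with
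$$|\Sigma_G|\leq K,\qquad\log|G|\leq K\log|A_G|,$$
and with the following property. In a test sequence for these groups, if $\Sigma_G$ is controlled, then $A_G$ is controlled. These choices do not depend on $X$. Condition \eqref{star} is required only for the characteristics of the groups of Lie type.
\end{lem}

{\bf Proof:} We distinguish finitely many cases, and a test sequence splits accordingly into finitely many subsequences.

Let $G=\Alt(n)$ with $n\geq31$. Take the largest $\nu$ such that $m=32^\nu-1\leq n$. Then $n\leq33m$. We put $A_G=\Alt(m)$ and apply theorem \ref{alt}.

Now let $G$ be of Lie type and of characteristic $p$. For a suitable power $q$ of $p$, one of the following holds.
\begin{itemize}
\item (a) There is a homomorphism $SL_s(\F_q)\to G$ with central kernel, where $s\geq3$ and $|G|\leq q^{100s^2}$.
\item (b) There is a homomorphism $Sp_4(\F_q)\to G$ with central kernel, and $|G|\leq q^{100}$.
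\end{itemize}
Case (a) is clear for $PSL_s(q)$. For a symplectic, orthogonal or unitary group of Witt index $s\geq3$, use the Levi factor of the stabilizer of a maximal totally singular subspace. For $G_2$, ${}^3D_4$, $F_4$, $E_6$, ${}^2E_6$, $E_7$ and $E_8$, use a subgroup of type $A_2$ generated by long root subgroups. The remaining groups are $PSp_4(q)$, $PSU_4(q)$, $PSU_5(q)$ and ${}^2F_4(q)$. They satisfy (b), because $Sp_4(q)\subset SU_4(q)\subset SU_5(q)$ and $Sp_4(q)\subset{}^2F_4(q)$; see \cite{mal} for the last inclusion.

In case (a) with $s=3$, and in case (b), choose a surjection $R\to\F_q$. Let $\Sigma_G$ be the image of $\Sigma$, and let $A_G$ be the image of a long root subgroup, which has order $q$. We apply theorem \ref{rank2}.

In case (a) with $s\geq4$, put $\nu=\lfloor s/4\rfloor$, so that $SL(V^4)\subset SL_s(\F_q)$. Let $\Sigma_G$ be the image of $\Sigma_4$, and let $A_G$ be the image of $u_{12}(\End(V))$, which has order $q^{\nu^2}\geq q^{s^2/49}$. We apply theorem \ref{linear}. \qed

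\medskip
{\bf Proof of theorem \ref{main}:}
For the finitely many exceptions in lemma \ref{large}, put $S_G=G$. For the other groups, theorem \ref{lns} gives
$$G=(g_1A_Gg_1^{-1})\cdots(g_kA_Gg_k^{-1})$$
with $k$ bounded. Let $S_G$ consist of $\Sigma_G$, the $g_i$, and their inverses. The size of $S_G$ is bounded by an absolute constant $\kappa$. In a test sequence, if $S_G$ is controlled, then $G$ is controlled.

Suppose that \eqref{poincare} fails for a space $X$ and a family of groups as in (i) or (ii). In both cases \eqref{star} holds. Let $\pi$ be the right regular representation on $L^2(G;X)$, for the uniform probability measure. This space is isometric to a closed subspace of $E$. The left side of \eqref{poincare} is at most $4\|f-P_Gf\|^2$. Since $|S_G|\leq\kappa$, we therefore find groups $G_j$ and functions $f_j$ with
$$P_{G_j}f_j=0,\qquad\|f_j\|=1,\qquad\max_{s\in S_{G_j}}\|\pi(s)f_j-f_j\|\to0.$$
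This is a test sequence in which $S_G$ is controlled. So $G$ is controlled, and $\|f_j\|=\|f_j-P_{G_j}f_j\|\to0$, which is a contradiction.

Finally, \eqref{poincare} for $X=\mathbb C$ shows that $S_G$ generates $G$. \qed

\medskip
{\bf Proof of corollary \ref{sym}:}
Add a transposition to $S_{\Alt(n)}$. If the resulting set is controlled, then so are $\Alt(n)$ and its other coset. We conclude as above. \qed

\end{document}
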